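\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\Ll}{\mathsf{L_1}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\prg}{\ensuremath{\mathsf{PRG}}}
\newcommand{\cnf}{\ensuremath{\mathsf{CNF}}}
\newcommand{\cnfx}{\ensuremath{\mathsf{CNF}^{\oplus}}}
\newcommand{\cF}{\mathcal{F}}

\title{Logarithmic Seed for Width-3 Branching Programs,\\ and Shorter Seeds for Read-Once CNFs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a pseudorandom generator for width-3 read-once branching programs with seed length $O(\log n)$ and error $1/\log^c n$, for any constant $c$. This seed length is optimal. The best earlier generator needed $\log n\cdot\poly(\log\log n)$ bits even for constant error. For read-once \cnf s, with or without parity constraints, we get seed length $O(\log n+\log(1/\eps)\log\log(1/\eps))$ for every error $\eps$.

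The width-3 generator uses no random restrictions. We cut a program into a few pieces, each of which is handled by a small-bias string, and add a second string that makes the pieces nearly independent.
\end{abstract}

\section{Introduction}

\subsection{Pseudorandom Generators}

Nisan's pseudorandom generator (\prg) \cite{Nis} fools read-once branching programs of length $n$ and polynomial width with $O(\log^2 n)$ random bits. A random function would need only $O(\log n)$. Explicit generators reach logarithmic seed length for few classes of programs. One is width 2, where small-bias distributions suffice \cite{SZ,BDVY}. Another is constant-width permutation programs, for which the best known seed length at error $\eps$ is $O(\log n\cdot\log(1/\eps))$ \cite{KNP,CDG}.

Width 3 has a longer history. \v{S}\'ima and \v{Z}\'ak \cite{SiZ} built a hitting set generator with seed length $O(\log n)$ for programs that accept more than $5/6$ of their inputs. Gopalan, Meka, Reingold, Trevisan and Vadhan \cite{GMRTV} handled every density $\eps$ with seed length $O(\log(n/\eps)(\log\log(n/\eps))^3)$. Meka, Reingold and Tal \cite{MRT} then obtained a true \prg, with seed length
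\[
\tO(\log(n/\eps))+O(\log n\cdot\log(1/\eps)).
\]
A better dependence on $\eps$ is known if the seeds may carry signed weights \cite{CHLTW}. The generators of \cite{GMRTV,MRT} apply about $\log\log n$ rounds of pseudorandom restrictions, each costing at least $\log n$ bits. So they miss the optimal seed length even for constant $\eps$.

The hitting set of \cite{GMRTV} comes from a \prg, with the same seed length, for read-once \cnf s that may also contain parity constraints. For read-once \cnf s, Lee \cite{Lee} lowered the exponent of $\log\log(n/\eps)$ from 3 to 2. Doron, Hatami and Hoza \cite{DHH} achieved $O(\log n)+\tO(\log(1/\eps))$ for a larger class, with several factors of $\log\log(1/\eps)$ in the second term.

\subsection{Our Results}

We improve the best known generators for both models. As in \cite{GMRTV}, \emph{explicit} means computable in time $\poly(n,1/\eps)$, and a branching program reads its input in a fixed, known order. (The generator of \cite{MRT} is also computable in small space; we do not address space.)

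\begin{theorem}\label{thm:bp}
Let $\kappa=1+\log(1/\eps)/\log\log n$. There is an explicit \prg\ with error $\eps$ for width-3 branching programs of length $n$ whose seed length is
\[
O(\kappa\log(2\kappa)\cdot\log n).
\]
In particular, the seed length is $O(\log n)$ whenever $\eps\ge 1/\log^{O(1)}n$.

The same bound holds for programs that read any fixed number $d$ of bits per step. For arbitrary $d\le\log n$ it holds with an additional term $O(\log(n/\eps)(\log\log(n/\eps))^2)$.
\end{theorem}

Seed length $\log n$ is necessary for any error below $1/2$: if a generator has fewer than $n$ outputs, some nonempty parity vanishes on all of them. So for $\eps\ge1/\log^{O(1)}n$, Theorem~\ref{thm:bp} replaces the hitting set generator of \cite{GMRTV} by a \prg\ of optimal seed length. It is asymptotically shorter than the generator of \cite{MRT} whenever $\log(1/\eps)\le(\log n)^{o(1)}$, and is never longer for $\eps\ge1/n$.

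Let \cnfx\ be the class of conjunctions of clauses and parity constraints on pairwise disjoint sets of variables. The generator does not know these sets.

\begin{theorem}\label{thm:cnf}
There is an explicit \prg\ with error $\eps$ for \cnfx\ formulas on $n$ variables whose seed length is $O(\log n+\log(1/\eps)\log\log(1/\eps))$.
\end{theorem}

For $\eps=1/\poly(n)$ this is $O(\log n\log\log n)$. The seed length is $O(\log n)$ down to $\eps=2^{-O(\log n/\log\log n)}$.

One would like seed length $O(\log(n/\eps))$ for every $\eps$, and we do not achieve this. At $\eps=1/\poly(n)$, Theorem~\ref{thm:cnf} is a factor $\log\log n$ away, and Theorem~\ref{thm:bp} only matches Nisan's bound. We also do not improve the known generators for combinatorial rectangles \cite{GMRTV,GY}.

\subsection{Techniques}

Our width-3 generator is the XOR of two independent strings with separate tasks. One estimates short stretches of the computation very accurately. The other makes different stretches roughly independent.

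\paragraph{A Toy Example.}
Let $f$ be the AND of $2^w$ disjoint clauses of width $w$, read in order. Cut the clauses into $1/\eta$ consecutive groups of equal size. If $N$ counts the false clauses in one group, then
\[
1-N\;\le\;\mathbf 1[N=0]\;\le\;1-N+\binom N2 .
\]
Both bounds have Fourier $\Ll$-norm $\poly(n)$, and their expectations differ by at most $\eta^2$. So bias $1/\poly(n)$ gets each group right to within $O(\eta^2)$. These errors add up to only $O(\eta)$.

It remains to make the groups nearly independent. There are only $1/\eta$ cuts between groups, so accuracy $\poly(\eta)$ at each cut is enough. We call a distribution \emph{splitting} if, at every cut, what a narrow program computes on the left is almost uncorrelated with what it computes on the right. This is much cheaper than fooling the program, because the errors need not be summed over $n$ positions.

\paragraph{Width 3 Branching Programs.}
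Following \cite{GMRTV}, sort the states of each layer by acceptance probability. The gap between the top and bottom states grows monotonically and is at most 1. We cut the program into pieces over which the gap barely changes. This use of a bounded potential is in the spirit of the weight argument of \cite{BRRY}.

Inside a piece, a walk rarely crosses from the top state to the bottom state or back. Between crossings it uses only two states per layer, and width-2 programs have small $\Ll$-norm. Crossings therefore play the role of false clauses, and expanding to first order in them gives the approximators we need.

\paragraph{Splitting Distributions.}
The tree construction of Impagliazzo, Nisan and Wigderson \cite{INW} is splitting, since a cut meets only one node at each level. It pays $\log\log n$ bits at each of $\log n$ levels. We use a tree of degree $\log^{\Omega(1)}n$ and pay no more per level. The children of a node share one source, as in \cite{NZ}. Their short private seeds are shrunk by alphabet reduction, as in \cite{GMRTV,GY,GKM}, until all remaining tests can be listed.

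\paragraph{Read-Once \cnf s.}
Here we keep the iterated restrictions of \cite{GMRTV}. We analyze one round with the decomposition of Forbes and Kelley \cite{FK}, truncated by the total width of the clauses in a term. This treats all widths at once, which is also the purpose of the subset-wise symmetric polynomials of \cite{DHH}. As in \cite{MRT,DHH}, we set aside the few clauses that fail to shrink, and as in \cite{DHH} the later rounds use shorter seeds.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:sand} builds the approximators and Section~\ref{sec:split} builds the splitting distribution. Section~\ref{sec:bp} combines them to prove Theorem~\ref{thm:bp}. Section~\ref{sec:cnf} proves Theorem~\ref{thm:cnf} and depends only on Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base 2, and we assume $n\ge4$ and $\eps\le1/4$. We write $\E[f]$ for the mean of $f$ on a uniform input. A random variable $X$ \emph{$\eps$-fools} $f$ if $|\E[f(X)]-\E[f]|\le\eps$. A \prg\ with error $\eps$ for a class is a map whose output on a uniform seed $\eps$-fools every member of the class.

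\paragraph{Branching Programs.}
Let $\Sigma=\zo^d$; the standard case is $d=1$. A width-3 program has layers $V_0,\dots,V_n$ with three states each. Every state of $V_{t-1}$ has one edge into $V_t$ for each symbol of $\Sigma$. On input $x\in\Sigma^n$ the program leaves a designated state of $V_0$ and follows the edges $x_1,\dots,x_n$. It accepts if it ends in a designated subset of $V_n$.

\paragraph{Small-Bias Spaces.}
A random variable $Z\in\zo^r$ is \emph{$\lambda$-biased} if $|\E[(-1)^{\langle\alpha,Z\rangle}]|\le\lambda$ for all $\alpha\ne0$. In that case Parseval's identity gives, for every $\phi:\zo^r\to\mathbb R$ and uniform $a$,
\begin{equation}\label{eq:parseval}
\E_a\Big[\big(\E_Z[\phi(a\oplus Z)]-\E[\phi]\big)^2\Big]\le\lambda^2\,\E[\phi^2].
\end{equation}

\begin{theorem}[\cite{NN,AGHP}]\label{thm:bias}
For all $r,m$ there is a map $\zo^{2m}\to\zo^r$, computable in time $\poly(r,m)$, whose output is $r2^{-m}$-biased.

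For all $n,K$ one can efficiently sample, from $O(K+\log\log n)$ bits, a string in $\zo^n$ that $2^{-K}$-fools every $[-1,1]$-valued function of at most $K$ coordinates. We call such a string \emph{almost $K$-wise independent}.
\end{theorem}

\paragraph{The $\Ll$-Norm.}
A \emph{checkerboard} is a function $\prod_{i}\phi_i(x_i)$ with $\phi_i:\Sigma\to\{\pm1\}$. For $f:\Sigma^n\to\mathbb R$, let $\Ll[f]$ be the least value of $\sum_j|c_j|$ over all ways to write $f=\sum_jc_jf_j$ with each $f_j$ a checkerboard. For $d=1$ this is the usual Fourier $\Ll$-norm.

This norm is submultiplicative and is unchanged by shifts $x\mapsto x\oplus y$. A $[-1,1]$-valued function of one symbol has norm at most 1, since it is an average of $\pm1$-valued ones. If $Y$ $\delta$-fools all checkerboards, then it $(\delta\,\Ll[f])$-fools every $f$.

\begin{theorem}[\cite{NN,Vio,GKM}]\label{thm:checker}
Checkerboards can be explicitly $\delta$-fooled with seed length $O(\log(n/\delta))$ when $d$ is a constant, and with seed length $O(\log(n/\delta)(\log\log(n/\delta))^2)$ when $d\le\log n$.
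\end{theorem}

For $d=1$ this is a small-bias generator. For constant $d$, a checkerboard is $(-1)^{Q}$ for an $\mathbb F_2$-polynomial $Q$ of degree at most $d$, so Viola's generator \cite{Vio} applies. The last bound is the generator of \cite{GKM} for Fourier shapes.

We also use the known fact that width-2 programs have small norm.

\begin{lemma}[\cite{SZ,BDVY}]\label{lem:w2}
Consider a walk with a fixed start that uses at most two states in each layer. Any $[-1,1]$-valued function of its state in a given layer has $\Ll$-norm at most $n+1$.
\end{lemma}
\begin{proof}
Encode the state in layer $u$ as $z_u\in\{\pm1\}$. Then $z_u=\alpha_u(x_u)z_{u-1}+\beta_u(x_u)$, where $\alpha_u,\beta_u$ take values in $\{0,\pm1\}$. Hence $\Ll[z_u]\le\Ll[z_{u-1}]+1$, and so $\Ll[z_u]\le n+1$. The function in question is $a+bz_u$ with $|a|+|b|\le1$.
\end{proof}

\section{Sandwiching Approximators for Pieces of a Program}\label{sec:sand}

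Fix a width-3 program. Let $p(v)$ be the probability of accepting from state $v$ when the remaining symbols are uniform. Name the states of $V_t$ so that $p(t,1)\ge p(t,2)\ge p(t,3)$, and define the \emph{gap}
\[
R_t=p(t,1)-p(t,3).
\]
The value $p(v)$ is the average of $p$ over the successors of $v$. So $p(t,1)$ is nondecreasing in $t$, $p(t,3)$ is nonincreasing, and $0\le R_0\le\dots\le R_n\le1$.

Fix layers $s<t$. For $v\in V_s$, let $F_v(x)$ be the value of $p$ at the state of $V_t$ reached from $v$ on input $x$. Thus $\E[F_v]=p(v)$. Put $\Lambda=20(n+1)^5$. The main result of this section is that a relative change of $\eta$ in the gap leads to approximation error $\eta^2$.

\begin{theorem}\label{thm:sand}
Let $\rho>0$ and $0<\eta\le1$. Suppose $R_{s+1}\ge\rho$ and $R_t-R_s\le\eta\rho$. Then for every $v\in V_s$ there are functions $A,E:\Sigma^n\to\mathbb R$ such that
\[
|F_v-A|\le E\ \text{ pointwise},\qquad \E[E]\le\eta^2,\qquad \E[A^2]\le6,\qquad \Ll[A],\Ll[E]\le\Lambda .
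\]
\end{theorem}

We first replace the program by two walks of width 2 and show that they rarely disagree with it. We then correct for the first disagreement.

\subsection{Two Walks of Width 2}

Let $s\le u\le t$. The \emph{raised walk} from layer $u$ starts at $(u,1)$ and follows the program up to layer $t$, with one change. Whenever it would enter a state $(\tau,3)$, it moves to $(\tau,1)$ instead. We call this a \emph{jump at $\tau$}. The \emph{lowered walk} starts at $(u,3)$, and jumps to $(\tau,3)$ whenever it would enter $(\tau,1)$. Each walk uses only two states per layer.

We use the superscript $+$ for the raised walk and $-$ for the lowered walk, and define the following functions of the input.
\begin{itemize}
\item $W_u^\pm$ is the value of $p$ at the state where the walk ends.
\item $F_u^\pm$ is the same value for the unmodified program, run from the same start.
\item $J^\pm_{u,\tau}$ indicates a jump at $\tau$, for $u<\tau\le t$.
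\item $N_u^\pm=\sum_\tau J^\pm_{u,\tau}$, and $N_u=N_u^++N_u^-$.
\end{itemize}
All of these depend only on the symbols after position $u$, and $J^\pm_{u,\tau}$ depends on no symbol after position $\tau$. A walk that never jumps agrees with the program, so
\begin{equation}\label{eq:zero}
|F_u^\pm-W_u^\pm|\le N_u^\pm .
\end{equation}

\begin{claim}\label{clm:jumps}
For $s\le u\le t$ we have $\E[N_u]\le\eta$.
\end{claim}
\begin{proof}
A step of the program preserves the expected value of $p$. A jump of the raised walk at $\tau$ then adds $R_\tau\ge\rho$. Therefore
\[
p(t,1)\ \ge\ \E[W_u^+]\ =\ p(u,1)+\sum_\tau R_\tau\E[J^+_{u,\tau}]\ \ge\ p(u,1)+\rho\,\E[N_u^+].
\]
In the same way $p(t,3)\le p(u,3)-\rho\,\E[N_u^-]$. Subtracting gives $\rho\,\E[N_u]\le R_t-R_u\le\eta\rho$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sand}}

\paragraph{Starting at the top or bottom.}
Define
\[
A_u^+=W_u^++\sum_\tau J^+_{u,\tau}\,(W_\tau^--W_\tau^+),\qquad E_u^+=\sum_\tau J^+_{u,\tau}\,N_\tau .
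\]
Define $A_u^-$ and $E_u^-$ by exchanging the superscripts $+$ and $-$. We treat the $+$ case; the other is symmetric.

We claim that $|F_u^+-A_u^+|\le E_u^+$. If the raised walk never jumps, then $A_u^+=W_u^+=F_u^+$. Otherwise let $\tau$ be its first jump. In layer $\tau$ the program is at $(\tau,3)$ and the raised walk is at $(\tau,1)$. Hence $F_u^+=F_\tau^-$ and $W_u^+=W_\tau^+$, and $J^+_{u,\tau'}=J^+_{\tau,\tau'}$ for all $\tau'>\tau$. It follows that
\[
A_u^+=W_\tau^-+\sum_{\tau'>\tau}J^+_{\tau,\tau'}\,(W_{\tau'}^--W_{\tau'}^+).
\]
By \eqref{eq:zero}, $|F_u^+-A_u^+|\le N_\tau^-+N_\tau^+=N_\tau\le E_u^+$, as claimed.

The functions $J^+_{u,\tau}$ and $N_\tau$ depend on disjoint sets of symbols. So Claim~\ref{clm:jumps} gives
\[
\E[E_u^+]=\sum_\tau\E[J^+_{u,\tau}]\,\E[N_\tau]\le\eta^2 .
\]
Similarly, $(N_u^+)^2=N_u^++2\sum_\tau J^+_{u,\tau}N_\tau^+$ has mean at most $\eta+2\eta^2$. Since $|A_u^+|\le1+N_u^+$, we get $\E[(A_u^+)^2]\le1+3\eta+2\eta^2\le6$.

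By Lemma~\ref{lem:w2}, $\Ll[W_u^\pm]\le n+1$. A jump indicator is a sum of two products of a state indicator with a $\zo$-valued function of one symbol, so $\Ll[J^\pm_{u,\tau}]\le2(n+1)$. Thus $A_u^\pm$ and $E_u^\pm$ have norm at most $8(n+1)^4$.

\paragraph{Starting anywhere.}
Run the program from $v$ until it is first in a top or bottom state. For $s\le u\le t$, let $I_u^+$ indicate that this happens at $(u,1)$, and let $I_u^-$ indicate that it happens at $(u,3)$. Let $I^0$ indicate that it has not happened by layer $t$. Exactly one of these indicators equals 1.

Until that moment the program occupies only middle states. So each indicator is a product of $\zo$-valued functions of single symbols, and has norm at most 1. We have $F_v=I^0p(t,2)+\sum_{u,\pm}I_u^\pm F_u^\pm$, and we set
\[
A=I^0\,p(t,2)+\sum_{u,\pm}I_u^\pm A_u^\pm,\qquad E=\sum_{u,\pm}I_u^\pm E_u^\pm .
\]
Then $|F_v-A|\le E$, and both norms are at most $1+16(n+1)^5\le\Lambda$. Finally, $I_u^\pm$ depends on no symbol after position $u$, so it is independent of $A_u^\pm$ and $E_u^\pm$. The bounds $\E[E]\le\eta^2$ and $\E[A^2]\le6$ follow by averaging. \qed

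\section{A Distribution that Splits at Every Cut}\label{sec:split}

Let $\|M\|$ be the largest absolute row sum of a matrix $M$. This norm is submultiplicative. A \emph{matrix program} of length $N$ is a sequence of maps $M_1,\dots,M_N$ from an alphabet to real $3\times3$ matrices of norm at most 1. We write $M(x)=M_1(x_1)\cdots M_N(x_N)$. We write $M_{\le s}(x)$ for the product of the first $s$ factors and $M_{>s}(x)$ for the product of the rest. Errors in fooling $M$ are measured in the norm $\|\cdot\|$.

\begin{definition}
A random variable $Z\in\Sigma^n$ is \emph{$\zeta$-splitting} if each symbol $Z_i$ is uniform and, for every matrix program and every $0\le s\le n$,
\[
\big\|\E[M(Z)]-\E[M_{\le s}(Z)]\,\E[M_{>s}(Z)]\big\|\le\zeta .
\]
\end{definition}

\begin{theorem}\label{thm:split}
Let $d\le\log n$, $0<\zeta<1/2$ and $\kappa=1+\log(1/\zeta)/\log\log n$. A $\zeta$-splitting random variable can be sampled from $O(\kappa\log(2\kappa)\log n)$ bits in time $\poly(n,1/\zeta)$.
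\end{theorem}

We may assume that $n$ exceeds a large absolute constant, since otherwise we output uniform symbols. Set
\[
e_0=8\Big\lfloor\frac{\log\log n}{16}\Big\rfloor,\qquad B=2^{e_0/8},\qquad \ell=2\big\lceil\log(1/\zeta)+\log\log n\big\rceil .
\]
Then $B2^{e_0}\le\log n$ and $\log B=\Omega(\log\log n)$. We first fool matrix programs of length $B$, and then use that generator at every node of a $B$-ary tree.

Both steps rely on one consequence of \eqref{eq:parseval}. Suppose $g(y)\in\zo^r$ is $\lambda$-biased for uniform $y$. For a map $M_i$ on $\zo^r$, put $\bar M_i(a)=\E_y[M_i(a\oplus g(y))]$. Applying \eqref{eq:parseval} to each of the nine entries gives, for uniform $a$,
\begin{equation}\label{eq:smooth}
\|\bar M_i(a)\|\le1,\qquad \E_a[\bar M_i(a)]=\E[M_i],\qquad \E_a\big\|\bar M_i(a)-\E[M_i]\big\|\le9\lambda .
\end{equation}

\subsection{Fooling Short Programs}

\begin{lemma}\label{lem:base}
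Matrix programs of length $B$ over $\zo^{e_0}$ can be $2^{-\ell}$-fooled with seed length $O(\ell)$, in time $\poly(n,2^\ell)$.
\end{lemma}
\begin{proof}
For a fixed distribution, the error is a convex function of each map $M_i$. So it is largest when every matrix $M_i(z)$ is a vertex of the unit ball, that is, when every row is plus or minus a standard basis vector. There are $216^{B2^{e_0}}=\poly(n)$ such programs. For each of them, all entries of $M(x)$ lie in $\{0,\pm1\}$.

Draw $N=O(4^\ell\log n)$ independent uniform inputs, with $N$ a power of two. Call an entry of one of these programs \emph{bad} if its sample mean differs from its true mean by more than $2^{-\ell}/3$. By Hoeffding's inequality, the expected number of bad entries is less than 1.

Fix the samples one at a time without increasing this expectation. Each sample has $2^{Be_0}\le n$ possible values. Each conditional probability concerns a sum of at most $N$ independent $\{0,\pm1\}$-valued variables, so dynamic programming computes it exactly. At the end no entry is bad. The generator outputs a uniformly chosen sample.
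\end{proof}

The next lemma doubles the length of the symbols.

\begin{lemma}\label{lem:double}
Let $e\ge e_0$ be even. Suppose $Y$ $\xi$-fools matrix programs of length $B$ over $\zo^e$. With $O(\ell+e)$ more random bits one can $(\xi+2^{-\ell})$-fool matrix programs of length $B$ over $\zo^{2e}$.
\end{lemma}
\begin{proof}
Take $g:\zo^e\to\zo^{2e}$ from Theorem~\ref{thm:bias}, with bias $\lambda=2e\,2^{-e/2}$. Since $B\le2^{e/8}$ and $e$ is large, $9B\lambda\le2^{-e/4}$. Let $k=\lceil4\ell/e\rceil$. Let $a_1,\dots,a_B\in\zo^{2e}$ be uniform and $k$-wise independent, and independent of $Y$. The values of a random polynomial of degree less than $k$ over $\mathbb F_{2^{2e}}$ provide these, at a cost of $2ek=O(\ell+e)$ bits. Output the symbols $a_i\oplus g(Y_i)$.

For fixed $a_1,\dots,a_B$, the mean of the product over $Y$ is within $\xi$ of $\prod_i\bar M_i(a_i)$. Write $\bar M_i(a_i)=\E[M_i]+D_i$. Expand the product from left to right, and stop expanding a term once it contains $k$ of the factors $D_i$.

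The term with no such factor is $\E[M]$. A term with between 1 and $k-1$ of them has mean zero, by $k$-wise independence. There are at most $B^k$ remaining terms. Each has norm at most $\prod_{i\in I}\|D_i\|$ for a set $I$ of size $k$, because its other factors have norm at most 1. By \eqref{eq:smooth} and $k$-wise independence, these terms contribute at most $(9B\lambda)^k\le2^{-\ell}$.
\end{proof}

Let $J$ be the least integer for which $e=2^Je_0$ is at least $12\ell$. Then $e<24\ell$ and $J=O(\log(2\kappa))$. Apply Lemma~\ref{lem:base} and then Lemma~\ref{lem:double} $J$ times. This yields a generator
\begin{equation}\label{eq:short}
Y:\zo^\Delta\to(\zo^e)^B,\qquad \Delta=O(\ell\log(2\kappa)),
\end{equation}
that fools matrix programs of length $B$ with error $(J+1)2^{-\ell}$.

\subsection{A Recursive Construction}

Let $h=\lceil\log n/\log B\rceil$ and $r_j=d+j\Delta$. For $j\le h$ we have $r_j=O(\ell^2\log n)$, so $r_j\le2^{3\ell}$. Theorem~\ref{thm:bias} therefore gives maps $g_j:\zo^e\to\zo^{r_j}$ with bias at most $2^{-3\ell}$.

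Define $G_j:\zo^{r_j}\to\Sigma^{B^j}$ as follows. The map $G_0$ is the identity. For $a\in\zo^{r_j}$ and $\sigma\in\zo^\Delta$, let
\[
G_{j+1}(a,\sigma)=G_j\big(a\oplus g_j(Y(\sigma)_1)\big)\circ\cdots\circ G_j\big(a\oplus g_j(Y(\sigma)_B)\big),
\]
where $\circ$ is concatenation. We also write $G_j$ for the output on a uniform seed. Put $\xi=(J+2)2^{-\ell}$.

\begin{lemma}\label{lem:tree}
For $0\le j\le h$, the random variable $G_j$ is $3j\xi$-splitting.
\end{lemma}
\begin{proof}
The case $j=0$ is immediate. We pass from $j$ to $j+1$. Each child receives a uniform seed, so every output symbol is uniform.

Take a matrix program of length $B^{j+1}$ and divide it into $B$ blocks of length $B^j$. Let $L_i(a)$ be the product over block $i$ on input $G_j(a)$, and put $P_i=\E[L_i]$. For fixed $a$, \eqref{eq:short} shows that the mean of $M(G_{j+1}(a,\sigma))$ over $\sigma$ is within $(J+1)2^{-\ell}$ of $\prod_i\bar L_i(a)$. Now replace the factors $\bar L_i(a)$ by $P_i$ one at a time. By \eqref{eq:smooth}, this costs at most $9B2^{-3\ell}\le2^{-\ell}$ on average over $a$. Hence
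\begin{equation}\label{eq:node}
\big\|\E[M(G_{j+1})]-P_1\cdots P_B\big\|\le\xi .
\end{equation}

Suppose the cut $s$ falls in block $c$, possibly at its boundary. Let $P'$ and $P''$ be the means under $G_j$ of the parts of block $c$ before and after the cut. By induction, $\|P_c-P'P''\|\le3j\xi$. Both $M_{\le s}$ and $M_{>s}$ are matrix programs, with identity matrices in the unused positions. So \eqref{eq:node} also gives
\[
\big\|\E[M_{\le s}(G_{j+1})]-P_1\cdots P_{c-1}P'\big\|\le\xi,\qquad
\big\|\E[M_{>s}(G_{j+1})]-P''P_{c+1}\cdots P_B\big\|\le\xi .
\]
Combining these four estimates bounds the splitting error by $3(j+1)\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Output the first $n$ symbols of $G_h$. We have $h\le\log n$ and $2^{-\ell/2}\le\zeta/\log n$. Also $3(J+2)\le2^{\ell/2}$, because $J\le\log(24\ell)$ and $\ell$ is large. Thus $3h\xi\le\zeta$. Since $\ell=O(\kappa\log\log n)$, the seed length is
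\[
d+h\Delta=O\Big(\frac{\log n}{\log\log n}\cdot\ell\log(2\kappa)\Big)=O(\kappa\log(2\kappa)\log n).
\]
The tree has $O(nB)$ nodes, so the running time is $\poly(n,1/\zeta)$.
\end{proof}

\section{A \prg\ for Width 3 Branching Programs}\label{sec:bp}

Theorem~\ref{thm:bp} follows from a reduction that holds for every $\eps$.

\begin{theorem}\label{thm:red}
Let $\zeta=(\eps/16)^4$ and $\delta=\zeta^2/(4\Lambda^2)$. Let $Y,Z\in\Sigma^n$ be independent. Suppose $Y$ $\delta$-fools checkerboards and $Z$ is $\zeta$-splitting. Then $Y\oplus Z$ $\eps$-fools every width-3 branching program.
\end{theorem}

The splitting property can be used only after $Y$ is fixed. So we need a piece to be fooled for a typical fixed value of $Y$, and not merely on average over $Y$. The next lemma provides this.

\begin{lemma}\label{lem:typical}
Under the hypotheses of Theorems~\ref{thm:sand} and~\ref{thm:red}, every $v\in V_s$ satisfies
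\[
\E_Y\Big|\E_Z[F_v(Y\oplus Z)]-p(v)\Big|\le2\eta^2+4\zeta .
\]
\end{lemma}
\begin{proof}
First, $Z$ is $\zeta$-biased. Given a nonzero $\alpha\in\Sigma^n$, let $M_i(x_i)$ be $(-1)^{\langle\alpha_i,x_i\rangle}$ times the identity matrix. Cut just before the last nonzero symbol of $\alpha$. Then $\E[M_{>s}(Z)]=0$ at this cut, because that symbol of $Z$ is uniform. So $|\E[(-1)^{\langle\alpha,Z\rangle}]|\le\zeta$.

Take $A$ and $E$ from Theorem~\ref{thm:sand}, and put $\psi(y)=\E_Z[A(y\oplus Z)]-\E[A]$. By \eqref{eq:parseval}, $\E[\psi^2]\le6\zeta^2$. Also $\Ll[\psi]\le2\Lambda$. Hence
\[
\E[\psi(Y)^2]\le6\zeta^2+4\delta\Lambda^2=7\zeta^2,
\]
and so $\E|\psi(Y)|\le3\zeta$. Since $|F_v-A|\le E$, for every $y$ we have
\[
\Big|\E_Z[F_v(y\oplus Z)]-p(v)\Big|\le|\psi(y)|+\E_Z[E(y\oplus Z)]+\E[E].
\]
The middle term has mean at most $\eta^2+\delta\Lambda\le\eta^2+\zeta$ over $Y$. The last term is at most $\eta^2$.
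\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Put $\rho=\eps/3$ and $\eta=\rho^2/18$. Let $v_t$ be the state reached in layer $t$ on input $Y\oplus Z$. We must show that $|\E[p(v_n)]-p(v_0)|\le\eps$.

\emph{Cutting the program.}
Let $s_0$ be the last layer with $R_{s_0}<\rho$, or $0$ if there is none. Both $p(v_0)$ and $\E[p(v_{s_0})]$ are averages of values of $p$ in layer $s_0$. So they differ by at most $\rho$; if $s_0=0$ they are equal.

Given $s_{j-1}<n$, let $s_j$ be the largest $t\le n$ with $R_t-R_{s_{j-1}}\le\eta\rho$. If this would give $s_j=s_{j-1}$, take $s_j=s_{j-1}+1$ instead. The process ends with $s_k=n$. Each piece is a single step or satisfies the hypotheses of Theorem~\ref{thm:sand}. Any two consecutive pieces together raise the gap by more than $\eta\rho$, so $k\le3/(\eta\rho)$.

\emph{The error on one piece.}
Consider a piece from layer $s$ to layer $t$, and fix $Y=y$. For $i\le t$, let $M_i(z)$ be the transition matrix of step $i$ on the symbol $y_i\oplus z$. For $i>t$, let $M_i$ be the identity. Apply the splitting property at $s$. Multiply on the left by the indicator vector of $v_0$, and on the right by the vector of values of $p$ on $V_t$. This gives
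\[
\Big|\E_Z[p(v_t)]-\sum_{v\in V_s}\Pr_Z[v_s=v]\cdot\E_Z[F_v(y\oplus Z)]\Big|\le\zeta .
\]
Since $\E_Z[p(v_s)]=\sum_v\Pr_Z[v_s=v]\,p(v)$, we conclude that
\[
\big|\E_Z[p(v_t)-p(v_s)]\big|\le\zeta+\sum_{v\in V_s}\Big|\E_Z[F_v(y\oplus Z)]-p(v)\Big| .
\]
If the piece is a single step, the last sum vanishes because $Z_t$ is uniform. Otherwise we average over $y$ and apply Lemma~\ref{lem:typical}. In both cases $|\E[p(v_t)-p(v_s)]|\le6\eta^2+13\zeta$.

\emph{Adding up.}
The total error is at most
\[
\rho+\frac3{\eta\rho}\,(6\eta^2+13\zeta)=2\rho+\frac{702\,\zeta}{\rho^3}\le3\rho=\eps .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bp}]
Take $Y$ from Theorem~\ref{thm:checker} and $Z$ from Theorem~\ref{thm:split}, and apply Theorem~\ref{thm:red}. Here $\log(1/\zeta)=O(\log(1/\eps))$, so $Z$ costs $O(\kappa\log(2\kappa)\log n)$ bits. Also $\log(n/\delta)=O(\log(n/\eps))$. For constant $d$, the string $Y$ therefore costs $O(\log(n/\eps))=O(\kappa\log n)$ bits. For general $d\le\log n$ it costs the additional term in the statement.
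\end{proof}

\section{A \prg\ for Read-Once \cnf s}\label{sec:cnf}

We now prove Theorem~\ref{thm:cnf}. In this section $d=1$, and $\ell=C\lceil\log(1/\eps)+\log\log n\rceil$ for a large constant $C$. Each round of the generator halves the width of almost all clauses. The exceptional clauses are collected, along with the parity constraints, in one factor of small $\Ll$-norm.

\begin{definition}
The class $\cF_w$ consists of the functions $f=h\cdot C_1\cdots C_m$ whose factors depend on pairwise disjoint sets of variables and satisfy the following. Each $C_i$ is a clause of width $w_i$ with $1\le w_i\le w$. The function $h$ is $\zo$-valued and $\Ll[h]\le2^{\ell/w}$. We call $f$ \emph{light} if $\sum_i2^{-w_i}\le\ell+1$.
\end{definition}

This class is closed under shifts. A light function has $m\le(\ell+1)2^w$ clauses. The indicator that a clause is false has norm 1, so a clause has norm at most 2. As in \cite{GMRTV}, formulas with too many clauses need no separate treatment.

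\begin{claim}\label{clm:light}
If $X$ $\xi$-fools all light members of $\cF_w$, then it $(\xi+2^{-\ell})$-fools all of $\cF_w$.
\end{claim}
\begin{proof}
If $f$ is not light, delete clauses until $\ell<\sum_i2^{-w_i}\le\ell+1$. The result $f'$ is light, with $0\le f\le f'$ and $\E[f']\le2^{-\ell}$. So $\E[f]$ and $\E[f(X)]$ both lie in $[0,\xi+2^{-\ell}]$.
\end{proof}

Let $\theta=2^{-8}$. For a width $w$, put $k=c_1(\ell+w)$ and $K=c_2k$. Here $c_1$ is a large integer constant, and $c_2$ is an integer constant that is large in terms of $c_1$. A round uses two independent strings $D,T\in\zo^n$.
\begin{itemize}
\item $D$ is almost $K$-wise independent.
\item Each bit of $T$ is the AND of its own eight bits of an almost $8K$-wise independent string.
\end{itemize}
These cost $O(\ell+w)$ random bits. The round replaces $f$ by the function $x\mapsto f(D\oplus(T\wedge x))$, where $\wedge$ acts bitwise. We say that $(D,T)$ is \emph{ideal} if instead all its bits are independent, with $D$ uniform and $\Pr[T_i=1]=\theta$.

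\subsection{Restrictions Preserve the Acceptance Probability}

\begin{lemma}\label{lem:preserve}
Let $U$ be uniform and independent of $(D,T)$. Then $X=D\oplus(T\wedge U)$ fools every light $f\in\cF_w$ with error $2\cdot2^{-\ell}$.
\end{lemma}
\begin{proof}
Write $C_i=\E[C_i]+g_i$, so that $\E[g_i]=0$ and $\Ll[g_i]\le1$. For $I\subseteq[m]$, let $g_I=\prod_{i\in I}g_i$ and $w(I)=\sum_{i\in I}w_i$. Since $f$ is light,
\begin{equation}\label{eq:count}
\sum_{I\subseteq[m]}2^{-w(I)}\le\exp(\ell+1).
\end{equation}
In particular, for every $k'$ at most $2^{k'}\exp(\ell+1)$ sets have $w(I)\le k'$.

Expand $\prod_iC_i$ from left to right, and stop expanding a term once its factors $g_i$ have total width above $k$. This gives
\[
f=h\sum_{w(I)\le k}c_I\,g_I+\sum_{j=1}^m\Psi_j\cdot h\prod_{i>j}C_i,
\qquad \Psi_j=\sum_{I\in\mathcal B_j}c_I\,g_I ,
\]
with coefficients $c_I\in[0,1]$. Here $\mathcal B_j$ consists of the sets $I$ with $\max I=j$ and $w(I)-w_j\le k<w(I)$.

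\emph{The first sum.}
Under the uniform distribution, the first sum, including the factor $h$, has mean $\E[f]$. Its norm is at most $2^{\ell+k}\exp(\ell+1)$.

The string $X$ is $2(1-\theta)^K$-biased. Indeed, a parity of at most $K$ bits has bias at most $2^{-K}$ because of $D$. A longer parity is unbiased unless $T$ vanishes on its first $K$ positions, which has probability at most $(1-\theta)^K+2^{-K}$. So for large $c_2$, the first sum is fooled with error $2^{-\ell}$.

\emph{The second sum.}
Fix $D$ and $T$. The bits of $X$ are then independent. The factor $h\prod_{i>j}C_i$ lies in $[0,1]$ and shares no variable with $\Psi_j$. So the $j$-th term has mean at most $|\bar\Psi_j|$ in absolute value, where
\[
\bar g_i=\E_U[g_i(X)],\qquad \bar\Psi_j=\sum_{I\in\mathcal B_j}c_I\prod_{i\in I}\bar g_i .
\]

Suppose first that $(D,T)$ is ideal. Then the $\bar g_i$ are independent and have mean zero. The probability over $U$ that $C_i$ is false is a product with one factor per literal. That factor is $1/2$ with probability $\theta$, and is otherwise $0$ or $1$ with equal probability. Hence
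\[
\E[\bar g_i^2]\le\Big(\frac\theta4+\frac{1-\theta}2\Big)^{w_i}=2^{-w_i}(1-\theta/2)^{w_i}.
\]
By \eqref{eq:count}, $\E[\bar\Psi_j^2]\le(1-\theta/2)^k\exp(\ell+1)$ in the ideal case.

Now return to the actual $(D,T)$. Every term in the expansion of $\bar\Psi_j^2$ lies in $[-1,1]$ and depends on at most $2(k+w)\le K$ positions of $D$ and $T$. So its mean differs from the ideal one by at most $2\cdot2^{-K}$. Therefore
\[
\E[\bar\Psi_j^2]\le(1-\theta/2)^k\exp(\ell+1)+2^{1-K}\big(2^{k+w}\exp(\ell+1)\big)^2 .
\]
For large $c_1$ and $c_2$, this is at most $\big(2^{-\ell-w}/(\ell+1)\big)^2$. By the Cauchy--Schwarz inequality and $m\le(\ell+1)2^w$, the second sum has mean at most $2^{-\ell}$ in absolute value.
\end{proof}

\subsection{Restrictions Halve the Width}

\begin{lemma}\label{lem:shrink}
Let $w$ be even with $2^w\ge\ell+1$, and let $f\in\cF_w$ be light. With probability at least $1-2\cdot2^{-\ell}$, the function $x\mapsto f(D\oplus(T\wedge x))$ belongs to $\cF_{w/2}$.
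\end{lemma}
\begin{proof}
Call a clause \emph{bad} if $T$ is 1 on more than $w/2$ of its variables. For ideal $T$ this has probability at most $2^w\theta^{w/2}=2^{-3w}$. There are $m\le2^{2w}$ clauses.

Let $b=\lceil\ell/w\rceil$, so that $\ell\le bw\le\ell+w\le K/3$. The probability that $b$ or more clauses are bad is at most
\[
2^{2wb}\big(2^{-3wb}+2^{-K}\big)\le2\cdot2^{-\ell}.
\]
Otherwise fewer than $\ell/w$ clauses are bad. Multiply them into $h$, together with any clauses that have become constant. Restricting and shifting do not increase the norm. So the new factor has norm at most $2^{\ell/w}\cdot2^{\ell/w}=2^{\ell/(w/2)}$.
\end{proof}

\subsection{A Recursive \prg\ Construction}

The recursion ends with the inclusion--exclusion argument used for read-once \cnf s in \cite{DETT}.

\begin{lemma}\label{lem:end}
If $2^w\le\ell$, then $\cF_w$ can be fooled with error $3\cdot2^{-\ell}$ and seed length $O(\log n+\ell\log\ell)$.
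\end{lemma}
\begin{proof}
Let $f$ be light, so $m\le(\ell+1)^2$. Let $S_j$ be the $j$-th elementary symmetric polynomial in the functions $1-C_i$, and put $q=6(\ell+1)$. By the Bonferroni inequalities,
\[
h\sum_{j\le q+1}(-1)^jS_j\ \le\ f\ \le\ h\sum_{j\le q}(-1)^jS_j .
\]
The means of the two bounds differ by at most $\E[S_{q+1}]\le(\ell+1)^{q+1}/(q+1)!\le2^{-\ell}$. Each bound has norm at most $2^\ell(m+1)^{q+1}=2^{O(\ell\log\ell)}$. So a string of bias $2^{-O(\ell\log\ell)}$ fools $f$ with error $2\cdot2^{-\ell}$. Now apply Claim~\ref{clm:light}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cnf}]
Let $w_0$ be the least power of two with $w_0\ge\log n+\ell$. We define $X_w$ for powers of two $w\le w_0$. If $2^w\le\ell$, take $X_w$ from Lemma~\ref{lem:end}. Otherwise draw a fresh pair $(D,T)$ for width $w$ and set
\[
X_w=D\oplus(T\wedge X_{w/2}).
\]
By Lemmas~\ref{lem:preserve} and~\ref{lem:shrink} and Claim~\ref{clm:light}, the error of $X_w$ on $\cF_w$ exceeds that of $X_{w/2}$ on $\cF_{w/2}$ by at most $5\cdot2^{-\ell}$. There are at most $\log w_0=O(\ell)$ rounds. So $X_{w_0}$ fools $\cF_{w_0}$ with error $O(\ell2^{-\ell})$.

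The generator outputs $Y\oplus X_{w_0}$, where $Y$ is an independent $2^{-w_0}$-biased string. Let $f$ be a \cnfx\ formula, and obtain $f'$ from it by deleting the clauses wider than $w_0$. The probability that some deleted clause is false is at most $2n2^{-w_0}\le2\cdot2^{-\ell}$, both for the generator and for the uniform distribution. A conjunction of parity constraints has norm at most 1, so every shift of $f'$ lies in $\cF_{w_0}$. The total error is thus $O(\ell2^{-\ell})$, which is at most $\eps$ for large $C$.

The round for width $w$ costs $O(\ell+w)$ bits, and the widths form a geometric sequence. So the seed length is
\[
O(w_0+\ell\log w_0+\ell\log\ell).
\]
If $\ell\le\sqrt{\log n}$, then $\ell\log w_0=O(\log n)$. Otherwise $\log w_0=O(\log\ell)$. In both cases the seed length is $O(\log n+\ell\log\ell)=O(\log n+\log(1/\eps)\log\log(1/\eps))$.
\end{proof}

\end{document}
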